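\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{notation}{Notation}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\W}{\mathbb W}
\newcommand{\B}{\mathbb B}
\newcommand{\g}{\mathfrak g}
\newcommand{\Ag}{\mathcal A_g}
\newcommand{\Ig}{\mathrm{Ig}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\title{Just-likely intersections of ordinary subvarieties of arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V,W$ be generically ordinary subvarieties of complementary dimension in a Shimura variety of odd characteristic $p$. We prove that the prime-to-$p$ isogenous pairs are Zariski dense in $V\times W$ whenever $V$ has big monodromy and the Shimura variety is of Hodge type with $\Q_p$-simple adjoint group. This includes $\Ag$.

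For orthogonal Shimura varieties, and for Hilbert modular varieties at inert primes, no monodromy hypothesis is needed. The result extends to products of these varieties, under the dimension conditions known for $Y(1)^n$.
\end{abstract}

\section{Introduction}

When do two families of abelian varieties in characteristic $p$ have isogenous members? Chai and Oort \cite[Proposition 7.3]{CO} showed that two non-isotrivial elliptic curves over the same base curve have isogenous fibres at infinitely many points. In terms of moduli, a curve in $Y(1)^2$ meets the Hecke correspondences as a dimension count predicts. Asvin G.\ \cite{As} extended this to all dimensions. If $V,W\subset Y(1)^n$ are generically ordinary and $\dim p_I(V)+\dim p_I(W)\ge |I|$ for every coordinate projection $p_I$, then isogenous pairs are dense in $V\times W$. The motivation was the following conjecture of an AIM group; see also \cite{AHS,UY}.

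\begin{conjecture}\label{aim}
Let $V,W$ be generically ordinary subvarieties of a simple Shimura variety modulo $p$, whose dimensions add up to at least the ambient dimension. Then the prime-to-$p$ Hecke correspondences meet $V\times W$ in a Zariski dense set.
\end{conjecture}

In the other cases in the literature, $W$ is a point or a special subvariety, or the ambient space is a surface. The case of a point is the ordinary Hecke orbit theorem of Chai and van Hoften \cite{vH}. Maulik, Shankar and Tang \cite{MST} treat a curve and special divisors in an orthogonal Shimura variety; see \cite{JSY} for non-ordinary curves. Asvin G., He and Shankar \cite{AHS} use $p$-power isogenies to treat two proper curves, one of them ample, in a Hilbert modular surface at a split prime. Urbanik and Yang \cite{UY} treat the Torelli locus and a product locus $\prod\mathcal A_{g_i}$ of codimension less than $3g-3$, in general for large $p$.

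Over $\mathbb C$ much more is known \cite{TT,ES}, and the natural hypothesis there is that $V$ be Hodge generic. Our first theorem is the analogue in characteristic $p$. We say that $V$ has \emph{big monodromy} if the Zariski closure of its geometric $\ell$-adic monodromy group contains $G^{\rm der}$.

\begin{theorem}\label{big}
Let $p>2$, and let $X$ be the ordinary locus of a Shimura variety of Hodge type with hyperspecial level at $p$. Suppose that its adjoint group is simple over $\Q_p$, as it is for $\Ag$. Let $V\subset X$ be a subvariety defined over $\overline{\F}_p$ with big monodromy, and let $W\subset X$ be any subvariety with $\dim V+\dim W\ge\dim X$. Then the prime-to-$p$ Hecke correspondences meet $V\times W$ in a Zariski dense set.
\end{theorem}

Our second theorem has no monodromy hypothesis.

\begin{theorem}\label{prod}
Let $p>2$ and $X=X_1\times\dots\times X_n$. Suppose that each $X_i$ is the ordinary locus of a $\mathrm{GSpin}$ Shimura variety of any dimension, or of a Hilbert modular variety for a field in which $p$ is inert, with hyperspecial level at $p$. Let $V,W\subset X$ be subvarieties with
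\[\dim p_I(V)+\dim p_I(W)\ge\sum_{i\in I}\dim X_i\qquad\text{for all }I\subset\{1,\dots,n\}.\]
Then the prime-to-$p$ isogenous pairs are Zariski dense in $V\times W$.
\end{theorem}

For $X_i=Y(1)$ this recovers the main theorem of \cite{As} in odd characteristic, with isogenies of degree prime to $p$. Theorem \ref{big} has the following consequence, which extends the density theorem of \cite{UY} for split Jacobians to every odd prime.

\begin{corollary}\label{jac}
Let $p>2$ and $g\ge3$, and let $W\subset\Ag$ be generically ordinary of codimension at most $3g-3$. The curves whose Jacobian is prime-to-$p$ isogenous to a member of $W$ are dense in $\mathcal M_g$. In particular, every ordinary abelian variety of dimension at most $3$ is an isogeny factor of the Jacobians of a dense set of curves of genus $g$.
\end{corollary}

We do not prove Conjecture \ref{aim} in general. In particular, we leave open whether simplicity over $\Q$ suffices in Theorem \ref{big}. We also do not treat $p=2$ or the arithmetic bases considered in \cite{As}.

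The proofs use two periods of an ordinary abelian variety, both invariant under prime-to-$p$ isogeny. The Serre--Tate parameter $q$ controls local intersections, much as in work of Voloch \cite{Vo}. The second period $z$ is the extension class of de Jong's reverse slope filtration \cite{dJ}. It supplies global positivity, through the argument of Yuan's equidistribution theorem \cite{Yu}. The main new ingredient is Theorem \ref{pert}, which plays for $z$ the role of the Ax--Schanuel theorem.

\begin{notation}
Throughout, $k$ is an algebraically closed field of characteristic $p>2$, and subvarieties are irreducible and locally closed. We write $\mathcal S$ for the canonical integral model \cite{Ki} attached to a group $G$, with small level away from $p$. We write $X$ for the ordinary locus of $\mathcal S_k$, assumed non-empty, and $d=\dim X$. We fix a finite map $\mathcal S\to\Ag$, with abelian scheme $A$. A \emph{Hecke point} of $X\times X$ is a point lying on a prime-to-$p$ Hecke correspondence.
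\end{notation}

\begin{notation}
In the orthogonal case $G=\mathrm{GSpin}(\mathsf L)$, where $\mathsf L$ is a self-dual $\Z_{(p)}$-lattice of signature $(d,2)$, and $A$ is a power of the Kuga--Satake scheme up to prime-to-$p$ isogeny. Here we use the Hecke correspondences of the full orthogonal group. That is, we also allow conjugation by vectors $\alpha\in\mathsf L$ of unit norm. Left multiplication by $\alpha$ on the Clifford algebra shows that these too induce prime-to-$p$ isogenies. This convention matters only for even $d$, where it is needed: consider two vertical curves in $Y(1)^2$.
\end{notation}

\section{Just-likely intersections in complementary dimension}

As in \cite{As}, we prove a statement about arbitrary subvarieties of $X\times X$. Let $\pi_I$ be the projection to $\prod_{i\in I}X_i^2$, and let $d_i=\dim X_i$. Theorem \ref{prod} is the case $Y=V\times W$ of the following.

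\begin{theorem}\label{diag}
Let $X$ be as in Theorem \ref{prod}, and let $Y\subset X\times X$ be a subvariety with $\dim\pi_I(Y)\ge\sum_{i\in I}d_i$ for all $I$. Then Hecke points are dense in $Y$.
\end{theorem}

\begin{lemma}\label{red}
It suffices to prove Theorem \ref{diag} for $n=1$ and $\dim Y=d$, over every $k$.
\end{lemma}
\begin{proof}
We may shrink $Y$, so it is enough to find one Hecke point. For $n=1$ we pass to a subvariety of dimension $d$.

In general, Rado's theorem on independent transversals gives an algebraically independent family in $k(Y)$ with $d_i$ members from each $k(\pi_iY)$. Shrink $Y$ so that these are restrictions of functions on $X_i^2$ regular along $\pi_i(Y)$. Let $k'$ be the algebraic closure of the field generated by the members with $i\ge2$, and let $Y'/k'$ be a component of the corresponding generic fibre. Then $\dim_{k'}\pi_1(Y')\ge d_1$, so some $y\in Y'(k')$ projects into a Hecke correspondence of $X_1$. The $k$-closure $Y_1$ of $y$ in $Y$ projects into the same correspondence. The members with $i\ge2$ remain independent on $Y_1$. Hence its projection to the other factors satisfies the hypothesis, and we conclude by induction.
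\end{proof}

\begin{proof}[Proof of Corollary \ref{jac}, assuming Theorem \ref{big}]
The Torelli locus is generically ordinary, and it has big monodromy by \cite{DM}. For the last assertion take $W=\{A_0\}\times\mathcal A_{g-h}$, where $A_0$ is principally polarized of dimension $h\le3$. Its codimension is $hg-h(h-1)/2\le3g-3$.
\end{proof}

We now recall the structure of $X$. The solutions of $\mathsf Fx=x$ and $\mathsf Fx=px$ in the Dieudonn\'e modules of $A$ at geometric points form $\Z_p$-local systems $H_0$ and $H_1$. The crystalline tensors of \cite{Ki} cut out a realization of $\operatorname{Lie}G$,
\[\g=\g_{-1}\oplus\g_0\oplus\g_1\subset\End(H_0\oplus H_1)\otimes\Q.\]
Put $E=\g_{-1}$ and $\Lambda=E\cap\Hom(H_1,H_0)$. The extension class of $A[p^\infty]$ is a section
\[q\in\Lambda\otimes\varprojlim\mathcal O^\times/p^n\]
in the \'etale topology, and the logarithmic differentials of its $d$ coordinates form a basis of $\Omega_X$. This is the statement that the completions of $X$ are subtori of the Serre--Tate tori, with cocharacter lattice $\Lambda$ \cite{No,vH}.

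Let $\Ig_n\to X$ be the finite \'etale cover parametrizing bases of $\Lambda/p^n$. Hecke correspondences preserve $\Lambda$ and $q$, and so they lift to $\Ig_n$.

\begin{lemma}\label{orbit}
If a component $I\times I'$ of $\Ig_n^2$ contains a Hecke point, then Hecke points are dense in it.
\end{lemma}
\begin{proof}
Let $x\in I(\overline{\F}_p)$. Hecke orbits in $X$ are dense \cite{vH}, so the closure of the orbit of $x$ contains a component of $\Ig_n$. The union of the components it contains is Hecke stable and meets the orbit, so it contains the orbit. Since the orbit meets $I'$, its closure contains $I'$.
\end{proof}

\section{Two notions of rank}

This section does not involve Shimura varieties. We develop one notion of rank for each of the two periods.

\subsection{Kummer classes}

Let $K$ be the separable closure of a finitely generated extension of $k$ of transcendence degree $e$, and put $\widehat K=\varprojlim K^\times/p^n$. For a finitely generated $\Z_p$-submodule $L\subset\widehat K$ put $K_n=K^{p^n}(L)$, and let $\rho_n$ be the dimension of the span of $d\log L$ in $\Omega_{K_n/k}$. Then $K_{n+1}=K_n^p(L)$ has index $p^{e-\rho_n}$ in $K_n$. A linear relation among these forms over $K_{n+1}$ remains one over $K_n$. Hence $\rho_n$ increases to a limit $\rho(L)$, and
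\[[K(L^{1/p^n}):K]\asymp p^{n\rho(L)}.\]
In particular, $\rho(L)$ depends only on $L\otimes\Q$.

The next statement is of Ax--Schanuel type, and its proof follows the idea of Ax \cite{Ax}. Related results in characteristic $p$ appear in \cite{Ko,GF}.

\begin{proposition}\label{ax}
We have $\rho(L)<e$ if and only if there is an algebraically closed field $k\subset k'\subset\overline K$ such that the image of $L$ in $\widehat{Kk'}$ has rank less than $\operatorname{trdeg}(Kk'/k')$.
\end{proposition}
\begin{proof}
If $\rho(L)=e$, the $K_n$ stabilize, so $K^{p^c}\subset K^{p^n}(L)$ for some $c$ and all $n$. This persists over any $k'$, so no such $k'$ exists.

Suppose that $\rho(L)<e$, and argue by induction on $e$. We may assume that $L$ is saturated in $\widehat K$ and has rank at least $e$. The forms $d\log$ of a basis of $L$ then have a non-zero space of relations over $K_n$. For large $n$, the reduced echelon basis of this space does not depend on $n$. If its entries were all in $k$, the Cartier operator would produce a relation over $\F_p$, contrary to saturation. So some $c\notin k$ lies in every $K_n$. For $k_1=\overline{k(c)}$ we get
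\[[Kk_1(L^{1/p^n}):Kk_1]\le[K(L^{1/p^n}):K(c^{1/p^n})]\asymp p^{n(\rho(L)-1)},\]
and the inductive hypothesis applies to $Kk_1/k_1$.
\end{proof}

\subsection{Polar parts}

Now let $R$ be a finitely generated normal $k$-domain of dimension $e\ge1$, with fraction field $K$ and integral closure $R^+\subset\overline K$. A \emph{place} $v$ is a multiplicative seminorm on $R^+$ that is trivial on $k$. We write $\deg f=\log|f|_v$ and $\deg^+=\max(0,\deg)$, and regard these as functions of $v$. Let $\beta$ be the maximum of $\deg^+$ on a fixed finite set of generators of $R$. The places with $\beta=1$ form a compact space $\mathcal V$. A place is \emph{Gauss} for $f_1,\dots,f_m$ if the $\deg f_i$ are finite and the value of $\deg$ on any polynomial in the $f_i$ is the maximum of its values on the terms.

For a Witt vector $Z=\sum p^i[z_i]\in\W(R^+)$ put $m_n(Z)=\max_{i\le n}\deg^+z_i$. We have the standard estimates
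\[m_n(Z+Z')\le\max(m_n(Z),m_n(Z')),\qquad m_n(ZZ')\le\max_{i+j\le n}(m_i(Z)+m_j(Z')).\]
Let $\W^\dagger$ be the ring of those $Z$ with $m_n(Z)\le C(n+1)\beta$ for some constant $C$. With $\sigma$ the Frobenius, put
\[\B=\{Z\in\W(R^+):Z-p\sigma Z\in\W^\dagger\}/\W^\dagger .\]
Since $p$ acts as $\sigma^{-1}$, this is a $\Q_p$-vector space. If $x\in\B$ is represented by $Z$, put $\|x\|=\lim p^{-n}m_n(Z)$, again a function of the place. For $a\in R^+$ let $\br a\in\B$ be the class of $\sum p^i[a^{p^i}]$.

\begin{lemma}\label{approx}
\begin{enumerate}
\item[(a)] The limit $\|x\|$ exists and is $O(\beta)$. At each place it is an ultrametric $\Q_p$-seminorm on $\B$.
\item[(b)] We have $\|\br a\|=\deg^+a$, $\ p\br a=\br{a^{1/p}}$, and
\[\|\br{a+b}-\br a-\br b\|\le\max(\deg^+a,\deg^+b)/p.\]
\item[(c)] For $x\in\B$ and $\epsilon>0$ there is $a\in R^+$ with $\|x-\br a\|\le\max(\|x\|/p,\epsilon\beta)$ at all places.
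\end{enumerate}
\end{lemma}

We call $a$ an \emph{$\epsilon$-approximation} of $x$. It satisfies $\max(\deg^+a,\epsilon\beta)=\max(\|x\|,\epsilon\beta)$.

\begin{proof}
Let $w=Z-p\sigma Z$, with $m_n(w)\le C(n+1)\beta$, and put $\epsilon_n=C(n+1)p^{-n}$. The equation $Z=p\sigma Z+w$ shows that $\max(p^{-N}m_N(Z),\epsilon_n\beta)$ is independent of $N\ge n-1$. So the limit exists, and this maximum equals $\max(\|x\|,\epsilon_n\beta)$. Since $Z=\sum_j(p\sigma)^jw$, we also have
\begin{equation}\label{sup}
\|x\|\le\sup_i p^{-i}m_i(w).
\end{equation}
Taking $w=[a+b]-[a]-[b]$, which is divisible by $p$, gives the last part of (b). The rest of (a) and (b) is clear.

For (c), put $a=z_n^{1/p^n}$ and $Z'=\sum_{i<n}p^i[z_i]$. The class $x-\br a$ is represented by $Z-Z'-\sum_{i\ge n}p^i[a^{p^i}]$, which is divisible by $p^{n+1}$. Its image under $1-p\sigma$ is $w-Z'+p\sigma Z'-p^n[z_n]$. So \eqref{sup} bounds its norm by $\max(\|x\|/p,\epsilon_n\beta)$.
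\end{proof}

Call a function \emph{divisorial} if it is a $\Q$-linear combination of functions $\max_i\deg^+b_i$, for finite families $b_i\in R^+$. Such a function is a $\Q$-Cartier divisor at infinity on a projective model of a finite extension $K'/K$. The divisors $\max_i\deg^+b_i$ are base point free, and non-negative functions are effective. We divide all intersection numbers by $[K':K]$. By the Stone--Weierstrass theorem, divisorial functions are dense in $C(\mathcal V)$.

Let $x_1,\dots,x_{e-1}\in\B$ have $\epsilon$-approximations $a_i$. For divisorial $D$, the intersection number $\deg^+a_1\cdots\deg^+a_{e-1}\cdot D$ converges as $\epsilon\to0$, by the monotonicity of products of nef divisors. The limit is a positive functional of $D$, hence a measure $\mu=\mu_{x_1,\dots,x_{e-1}}$ on $\mathcal V$. Put
\[\delta(x_1,\dots,x_e)=\int\|x_e\|\,d\mu=\lim_{\epsilon\to0}\frac{[K':k(a_1,\dots,a_e)]}{[K':K]},\]
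where the degree of a transcendental extension is read as $0$. This is symmetric, and it vanishes if two arguments agree. In particular $\|x_i\|=0$ on the support of $\mu$, for $i<e$. Also $\delta$ is continuous on finite-dimensional subspaces, and it is invariant under $\operatorname{Aut}(\overline K/K)$ and under localization of $R$.

\begin{lemma}\label{yuan}
\begin{enumerate}
\item[(a)] For $0\ne f\in R^+$ and $c>0$ we have $\int\max(\deg f,-c)\,d\mu\ge0$.
\item[(b)] If $\psi\in C(\mathcal V)$ and $\int\psi\,d\mu>0$, then there are $0\ne f\in R^+$ and $M$ with $\deg f\le\psi+M\sum_{i<e}\|x_i\|$ on $\mathcal V$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) For rational $c$, the divisor $\max(\deg f,-c\beta)$ becomes effective after adding $\operatorname{div}f$.

(b) Choose $\eta>0$ and nef divisorial $A_1,A_2$ with $A_1-A_2\le\psi-\eta$ and $\int(A_1-A_2)\,d\mu>0$. Let $D=\sum\deg^+a_i$. Each summand has square zero, so
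\begin{multline*}
(MD+A_1)^e-e(MD+A_1)^{e-1}A_2\\
=e!\,M^{e-1}\deg^+a_1\cdots\deg^+a_{e-1}\cdot(A_1-A_2)+O(M^{e-2}),
\end{multline*}
uniformly in $\epsilon\le1$. Fix $M$ large, and then take $\epsilon<\eta/(eM)$ small. By Siu's criterion \cite[Theorem 2.2.15]{La}, whose proof works in any characteristic, $MD+A_1-A_2$ is big. Take for $f$ the $m$-th root of a non-zero section of its $m$-th multiple.
\end{proof}

\begin{lemma}
The sets $\{x_1,\dots,x_e\}$ with $\delta>0$ are the bases of a matroid on $\B$, whose flats are $\Q_p$-subspaces.
\end{lemma}
\begin{proof}
A transcendence basis $t_i\in R$ gives a basis $\br{t_i}$. Let $(x_i)$ and $(y_i)$ be bases. Lemma \ref{yuan}(b), applied to $y_1,\dots,y_{e-1}$ and $\psi=\|y_e\|-c$ with $c>0$ small, gives $f$ with $\deg f\le M\sum_{i\le e}\|y_i\|-c$. By Lemma \ref{yuan}(a), the $\|y_i\|$ cannot all vanish on the support of the non-zero measure $\mu_{x_1,\dots,x_{e-1}}$. This is the exchange axiom. The flats are intersections of the subspaces $\{y:\int\|y\|\,d\mu=0\}$.
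\end{proof}

We write $r$ for the rank and $\cl$ for the closure in this matroid. A finite-dimensional subspace $L$ is \emph{dependent} if $r(L)<\dim L$. Independence can be detected at a single place.

\begin{lemma}\label{local}
Give variables $T_i$ weights $w_i>0$, and put $\eta_0=\frac12\min w_i$. Let $P\in k[T_1,\dots,T_e]$ be homogeneous of weight $\omega$. Let $x_i\in\B$ and $a_i\in R^+$. Suppose that at some place $v$:
\begin{enumerate}
\item[(i)] $\|x_i-\br{a_i}\|\le w_i/p$ and $\deg a_i\le w_i$ for all $i$, with $\deg a_i=w_i$ for $i\ge2$;
\item[(ii)] $\deg P(a)>\omega-\eta_0$, and $v$ is Gauss for $P(a),a_2,\dots,a_e$.
\end{enumerate}
Then $x_1,\dots,x_e$ are independent.
\end{lemma}
\begin{proof}
Consider $\epsilon$-approximations with $\epsilon\beta(v)\le\min w_i/p$. Let $K_0/K$ be a finite extension containing the $a_i$ and one system of such approximations. The hypotheses then hold at every place extending $v|_{K_0}$.

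Let $a'_i\in K'\supset K_0$ be any other system. At each extension of $v|_{K_0}$ to $K'$ we have $\deg(a_i'-a_i)\le w_i/p$, by Lemma \ref{approx}(b). Thus $P(a'),a'_2,\dots,a_e'$ have the same leading terms as $P(a),a_2,\dots,a_e$. All these extensions therefore induce the same Gauss valuation on $K_1=k(P(a'),a'_2,\dots,a'_e)$, and its value group and residue field lie in those of $K_0$.

The valuation $v|_{K_0}$ is an Abhyankar valuation, hence defectless \cite{Ku}. Summing over its extensions, the fundamental inequality gives $[K':K_1]\ge[K':K_0]$. Since $[k(a'):K_1]\le\deg_{T_1}P$, we get $\delta>0$.
\end{proof}

\subsection{Families of dependent subspaces}

If $r(L)=\dim L-1$, then submodularity shows that $L$ has a smallest dependent subspace.

\begin{theorem}\label{pert}
Let $L\subset L'\subset\B$ be finite-dimensional, with $r(L)=\dim L-1$, and let $N$ be the smallest dependent subspace of $L$. Let $\phi,\phi_j:L\to L'$ be linear maps with $p^{-j}(\phi_j-\mathrm{id})\to\phi$. If $r(\phi_jL)<\dim L$ for all large $j$, then $\phi(N)\subset\cl(L)$.
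\end{theorem}

The idea is as follows. Along a fibre of $L$, the displacement $p^j\phi$ must be tangent to the relation satisfied by the leading terms of $L$. Multiplication by $p$ acts on leading terms by inverse Frobenius. So several consecutive values of $j$ impose incompatible linear conditions.

\begin{proof}
Suppose that $y\in\phi(N)$ is not in $\cl(L)$. Adjoin to $L$ elements that are independent over $L\cup\{y\}$, and put $\phi=0$ and $\phi_j=\mathrm{id}$ on them. We may thus assume that $\dim L=e$. Let $\mu$ be the measure attached to $e-1$ independent elements of $L$. We have $e\ge2$: for $e=1$ the measure has full support, and $\|x\|\equiv0$ implies $x=0$ by the proof of Lemma \ref{approx}.

Choose $v_\infty$ in the support of $\mu$ with $\|y\|_{v_\infty}>0$. Let $x_1,\dots,x_e$ be a basis of $L$ that is orthogonal for the seminorm $\|\phi(\cdot)\|_{v_\infty}$. Let $I$ be the set of $i$ with $\|\phi x_i\|_{v_\infty}>0$, and put $w_i=\|\phi x_i\|_{v_\infty}$ for $i\in I$. The $x_i$ with $i\notin I$ are independent, because their span does not contain $N$.

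\medskip\noindent\emph{Step 1: a base point.}
Choose $t\in R$ with $\br t\notin\cl(L)$. Let $a_i\in K'$ be fine approximations of the $x_i$, and put $m=[K':K]$. In this step, implied constants do not depend on the approximations. Let $Q\in k(t)[T_1,\dots,T_e]$ be the power of the irreducible relation among the $a_i$ for which
\[\deg_{T_i}Q=[K':k(t,(a_l)_{l\ne i})].\]
These degrees are $O(m)$, and one of them with $i\in I$ is $\gg m$. Fix small weights $w_i>0$ for $i\notin I$. A monomial $T^\alpha$ of $Q$ of maximal weight then has $\alpha_i\gg m$ for some $i\in I$, say $i=1$.

Give $k(t,a_2,\dots,a_e)$ the Gauss valuation with $\deg t=0$ and $\deg a_i=w_i$. Count the $O(m)$ embeddings of $K'$ into a valued algebraic closure of this field, with inseparable multiplicity. By the Newton polygon of $Q$, at least $\alpha_1$ of them have $\deg a_1\le w_1$. For a generator $t'$ of $R$, the Newton polygon of its minimal polynomial bounds the sum of $\deg^+t'$ over all embeddings by
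\[\sum_{i\ge2}w_i\,[K':k(t,t',(a_l)_{l\ne1,i})]=O(m).\]
So there is a place $v_0$, Gauss for $a_2,\dots,a_e$, with $\deg a_1\le w_1$ and $\beta(v_0)=O(1)$. If the approximations were fine enough, condition (i) of Lemma \ref{local} holds at $v_0$. We now fix $v_0$. All finer approximations have the same leading terms of weight $w_i$ at $v_0$.

The homogeneous polynomials whose value at $a$ has degree less than their weight generate a prime ideal. It is non-zero, by Lemma \ref{local} applied to $T_1$. It meets $k[T_2,\dots,T_e]$ trivially. Hence it is generated by an irreducible homogeneous $P$ involving $T_1$, of weight $\omega$ say.

If $T_i$ occurs in $P$ only through $T_i^p$, replace $(x_i,w_i,a_i)$ by $(p^{-1}x_i,pw_i,a_i^p)$. We may thus assume that $\partial_iP\ne0$ for every $T_i$ that occurs.

\medskip\noindent\emph{Step 2: constants and auxiliary functions.}
Choose $0<\eta<\eta_0$ outside $\sum\Q w_i$, with $\deg P(a)<\omega-\eta$ at $v_0$. Among the $i\in I$ for which $T_i$ occurs in $P$, let $J$ be the set of those of minimal weight $w_*$, and let $J'$ be the rest. Choose $\frac12<\theta<1$ and $\kappa_0>0$ with
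\begin{equation}\label{const}
(1-\theta)w_*+2\kappa_0\le\min\bigl\{\eta,\ 2(1-\theta)w_*,\ (1-\theta)w_i\ (i\in J')\bigr\}.
\end{equation}
Let $\epsilon>0$ be small. From now on, implied constants depend only on the data chosen before $\epsilon$.

Choose a continuous function $\chi$ on $\mathcal V$, depending only on the restriction of a place to some finite extension of $R$, with the following properties. First, $\chi(v_\infty)=0$ and $\mu(\chi=1)=0$. Second, on $\{\chi\le1\}$ each function $\|\phi(\sum n_ix_i)\|$ with $0\le n_i<p$ is within $\epsilon$ of its value at $v_\infty$. We extend $\chi$ to all places with $\beta>0$, so that it is invariant under rescaling.

Let $0<\epsilon'<\epsilon\,\mu(\chi<1)/\mu(\mathcal V)$. Lemma \ref{yuan}(b) gives $f\neq0$ and $M$ with
\begin{equation}\label{f}
\deg f-M\sum\|x_i\|\le\begin{cases}\epsilon'\beta&\text{everywhere},\\-2p^{e+2}\beta&\text{where }\chi=1.\end{cases}
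\end{equation}
By Lemma \ref{yuan}(a), the open set $\mathcal U=\{\chi<1,\ \deg f>-\epsilon\beta\}$ has positive measure. So Lemma \ref{yuan}(b) also gives $f'\neq0$ and $M'$ with $\deg f'\le-\beta+M'\sum\|x_i\|$ outside $\mathcal U$.

\medskip\noindent\emph{Step 3: the fibre.}
Let $B$ be a power of $p$, large in terms of everything above. Choose $B^{-2}$-approximations $a_i$ of $x_i$ and $b_i$ of $\phi x_i$. Let $R'\subset R^+$ be a finite $R$-algebra over which these elements, $f$, $f'$ and $\chi$ are defined. Consider the places of $R'$ that are Gauss for $a_2,\dots,a_e$ with $\deg a_i=w_i$. They form the Berkovich space $\Gamma$ of an affine curve over the completion of $k(a_2,\dots,a_e)$. It contains $v_0$, and $\beta$ is proper on it. We lift its points to $R^+$ arbitrarily.

We use the maximum principle on $\Gamma$ in the following form \cite{Th}. Let $\mathcal D$ be a relatively compact open set, let $f_0,f_1,\dots$ be regular functions, and suppose that the $f_l$ with $l\ge1$ have no zero on $\overline{\mathcal D}$. Then, for real $c_l$, the function $\deg f_0+\sum_{l\ge1}c_l\deg f_l$ attains its maximum over $\overline{\mathcal D}$ on the boundary.

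Call a point of $\Gamma$ \emph{good} if $\beta\le2B$ and $\deg P(a)<\omega-\eta$. Suppose that $\beta\le 2B$ and $\deg P(a)\le\omega-\eta$. Then $\deg a_1\le w_1$, since otherwise the terms of highest degree in $T_1$ would dominate. Thus $\|x_i\|\le w_i$, and condition (i) of Lemma \ref{local} holds. The equality $\deg P(a)=\omega-\eta$ would give condition (ii), because $\eta\notin\sum\Q w_i$. It is therefore impossible. So the good points form an open and closed subset of $\{\beta\le2B\}$.

Apply the maximum principle to $\deg f'$ on the set of good points with $\beta<B$. It gives a good point $v_1$ with $\beta(v_1)=B$ at which $\deg f'$ is at least its value at $v_0$. Since $B$ is large, this forces $v_1\in\mathcal U$.

\medskip\noindent\emph{Step 4: one linear condition for each $j$.}
Let $B/p^e\le p^j\le B/p$. Put $c_i=b_i^{1/p^j}$ and
\[\ell_j=\deg\Bigl(\sum_{i\in J}\partial_iP(a)^{p^j}b_i\Bigr)-p^j(\omega-w_*).\]
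Let $\Sigma$ be the compact set of good points with $\chi\le1$ and $\beta\ge p^{j-2}$. On $\Sigma$ we have $\deg^+b_i=(w_i+O(\epsilon))\beta$ for $i\in I$, and $\deg^+b_i=O(\epsilon)\beta$ for $i\notin I$. Hence $\ell_j\le(w_*+O(\epsilon))\beta$ on $\Sigma$.

Where moreover $\beta\le\theta p^j$, we have $\deg c_i<w_i$. Lemma \ref{approx} and the hypothesis on $\phi_j$ then give $\|\phi_jx_i-\br{a_i+c_i}\|\le w_i/p$. As the $\phi_jx_i$ are dependent, Lemma \ref{local} excludes $\deg P(a+c)=\omega-\eta$. So
\[\Sigma_0=\{v\in\Sigma:\ \beta\le\theta p^j,\ \deg P(a+c)<\omega-\eta\}\]
is open and closed in $\Sigma\cap\{\beta\le\theta p^j\}$. It contains the points of $\Sigma$ with $\beta=p^{j-2}$, since there $\deg c_i\le w_i/p$.

At a point of $\Sigma_0$ with $\beta=\theta p^j$, expand $P(a+c)-P(a)$ in powers of $c$. The term in $c^\alpha$ has degree at most $\omega-\sum\alpha_i(w_i-\deg c_i)$. By \eqref{const}, the whole sum has degree at most $\omega-(1-\theta)w_*-\kappa_0$, and so does each term other than the linear ones indexed by $J$. At such a point, therefore,
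\begin{equation}\label{gain}
\ell_j\le w_*\beta-\kappa_0p^j.
\end{equation}

Let $\mathcal D$ be the set of points of $\Sigma\setminus\Sigma_0$ with $\beta<2B$ and $\deg f>-B$. By \eqref{f}, we have $\deg f<-B$ at the points of $\Sigma$ with $\chi=1$. So $\mathcal D$ is open in $\Gamma$, and it contains $v_1$. Each of its boundary points satisfies $\beta=2B$, or $\deg f=-B$, or \eqref{gain}. Fix $i\in J$ and put $\kappa=\frac12\min(1,\kappa_0p^{-e})$. In each of the three cases,
\[\ell_j-\deg b_i+\deg f+\kappa\,(2B-w_*^{-1}\deg b_i)\le O(\epsilon B).\]
By the maximum principle this also holds at $v_1$, which gives
\begin{equation}\label{small}
\ell_j(v_1)\le(w_*-\kappa+O(\epsilon))B.
\end{equation}

\medskip\noindent\emph{Step 5: the contradiction.}
Let $g_1,\dots,g_s$ be an $\F_p$-basis of the $\F_p$-span of the $\partial_iP$ with $i\in J$. Then
\[\sum_{i\in J}\partial_iP(a)^{p^j}b_i=\sum_l g_l(a)^{p^j}\tilde b_l,\]
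where each $\tilde b_l$ is a non-trivial $\F_p$-combination of the $b_i$ with $i\in J$. The $g_l$ have weight $\omega-w_*<\omega$, so they remain $\F_p$-independent modulo $P$. Their Moore determinant is therefore prime to $P$. At a good point, a homogeneous polynomial prime to $P$ has degree equal to its weight.

Cramer's rule, applied to $s\le e$ consecutive values of $j$, now gives $\deg\tilde b_1\le\max_j\ell_j$ at $v_1$. On the other hand, the orthogonality of the $x_i$, the choice of $\chi$ and Lemma \ref{approx}(b) give $\deg\tilde b_1\ge(w_*-\epsilon)B$ at $v_1$. For small $\epsilon$ this contradicts \eqref{small}.
\end{proof}

\section{The second period}

Let $\Spec R\to X$ be a morphism, with $R$ as above. We assume that its image lies in an affine open subset of $\Ag$ that has \'etale coordinates and over which $H^1_{\rm dR}$ is free. The local systems $H_i$ and $E$ become constant over $R^+$. Let $\Ag^*$ be the minimal compactification. Its ordinary locus is affine, because the Hasse invariant is a section of an ample line bundle.

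\begin{proposition}\label{period}
There is a canonical linear map $z:E\to\B$ with the following properties.
\begin{enumerate}
\item[(a)] It is compatible with Hecke correspondences and with $k$-homomorphisms $R^+\to R_1^+$, in particular with the Galois action.
\item[(b)] We have $\br t\in\cl(z(E))$ for every regular function $t$ on the ordinary locus of $\Ag^*$.
\item[(c)] If $R$ is smooth and $\vartheta\in\g_0$ comes from $\End(A_R[p^\infty])\otimes\Q$, then $z([\vartheta,E])=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
The estimate for products shows that $\sum p^iP_i(y_1,\dots,y_m)\in\W^\dagger$ whenever $y_l\in\W^\dagger$ and the $P_i$ are polynomials over $\W(k)$ of degree $O(i+1)$. In particular $(\W^\dagger,p)$ is a henselian pair, so our point lifts to $\mathcal S(\W^\dagger)$. The de Rham cohomology of the lift is a $\W^\dagger$-structure $D^\dagger$ on the Dieudonn\'e module $(H_0\oplus H_1)\otimes\W(R^+)$.

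Any other lift to $\Ag(\W^\dagger)$ gives the same $D^\dagger$. Indeed, the comparison is the Taylor series of the Gauss--Manin connection, and this has the above form because $v_p(p^n/n!)\ge n/2$. Thus $D^\dagger[1/p]$ is the value on $\W^\dagger$ of the overconvergent isocrystal of $A$. Polarized prime-to-$p$ isogenies lift to $\W^\dagger$. So does the Frobenius isogeny, whose kernel lifts to the connected part of the $p$-torsion. Hence $D^\dagger$ is preserved by these isogenies, by $\mathsf F$ and by $\mathsf V$.

An element $h\in H_1$ satisfies $h=\mathsf Vh$. In a basis of $D^\dagger$ this gives $m_n(h)\le O(n+1)\beta+m_n(h)/p$, so $H_1\subset D^\dagger$. The polarization is perfect on $D^\dagger$ and pairs $H_1$ with $H_0$. Therefore
\[D^\dagger=(1+Z)\bigl((H_0\oplus H_1)\otimes\W^\dagger\bigr)\]
for some $Z\in\Hom(H_0,H_1)\otimes\W(R^+)$, which is unique modulo $\W^\dagger$. Stability under $\mathsf F$ says that $Z-p\sigma Z$ has entries in $\W^\dagger$. We put $z(\lambda)=\operatorname{tr}(\lambda Z)\in\B$. Property (a) is then clear.

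For (c), Kedlaya's theorem \cite{Ke} says that morphisms between the convergent $F$-isocrystals underlying overconvergent ones are overconvergent. So $\vartheta$ preserves $D^\dagger[1/p]$. This means that $[\vartheta,Z]$ has entries in $\W^\dagger[1/p]$, which gives (c).

We turn to (b). Choose a $G$-equivariant projector $\varpi$ from the endomorphisms of the symplectic representation onto $\operatorname{Lie}G$. Its de Rham realization is algebraic and commutes with Frobenius \cite{Ki}. So it acts on $\End(D^\dagger)[1/p]$, and on $\End(H_0\oplus H_1)[1/p]$ preserving the grading. The projector $\iota$ onto $H_1$ lies in $\g$, and $\iota-Z=(1+Z)\iota(1-Z)$ preserves $D^\dagger$. It follows that $(1-\varpi)Z$ has entries in $\W^\dagger[1/p]$. Thus the class of $Z$ lies in $\g_1\otimes\B$. As the trace form pairs $\g_1$ perfectly with $E$, every entry of this class lies in $z(E)$.

Fix a place, with values in a complete algebraically closed field $\mathsf C$. Let $\mathrm{Ha}$ be the Hasse invariant of the semi-abelian model over $\mathcal O_{\mathsf C}$. Since $\deg^+t\le-C_t\log|\mathrm{Ha}|$, it suffices to prove that
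\begin{equation}\label{hasse}
\max_{i,j}\|Z_{ij}\|\ge\frac{-\log|\mathrm{Ha}|}{g(p-1)}.
\end{equation}

The Dieudonn\'e crystal extends to a logarithmic $F$-crystal on a smooth toroidal compactification of $\Ag$ (\cite[VI.1]{FC}, \cite[\S1.3]{MP}). Lift our $\mathcal O_{\mathsf C}$-point to $\W(\mathcal O_{\mathsf C})$ by sending local coordinates, including the boundary equations, to Teichm\"uller elements. We obtain a free $\W(\mathcal O_{\mathsf C})$-module $D^+$ stable under $\mathsf F$ and $\mathsf V$. The Taylor series argument, applied at this one place, shows that elements of $D^\dagger$ have coordinates with $m_n=O(n+1)$ in a basis of $D^+$.

Work in this basis, and let $h\in H_0$. Since $h+Zh\in D^\dagger$ and $H_1\subset D^\dagger$, we have $m_n(h)\le m_n(Z)+O(n+1)$. The equation $ph=\mathsf Vh$ gives $m_n(h)\le m_{n+1}(h)/p$. Hence $\max\|Z_{ij}\|\ge m_0(h)$. Finally, a basis of $H_0$ maps to a basis of $H^1(A_{\mathsf C},\mathcal O)$ fixed by the Hasse--Witt operator. Its determinant relative to an integral basis has absolute value $|\mathrm{Ha}|^{-1/(p-1)}$. This proves \eqref{hasse}.
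\end{proof}

\section{Proof of density}

Let $Y\subset X\times X$ have dimension $d$. At its geometric generic point we have lattices $\Lambda,\Lambda'$, spaces $E,E'$, and periods $q,q'$ and $z,z'$. The coordinates of $q$ and $q'$ together have $\rho=d$, because their logarithmic differentials span $\Omega_Y$. By Proposition \ref{period}(b), the space $z(E)+z'(E')$ has rank $d$. We pull back $r$ and $\cl$ to $E\oplus E'$.

A \emph{frame} is a pair of bases $(\lambda_i)$ of $\Lambda$ and $(\lambda'_i)$ of $\Lambda'$. It gives coordinates $q_i,q_i'$ and elements $z_i=z(\lambda_i)$, $z'_i=z'(\lambda_i')$. We call the frame
\begin{itemize}
\item \emph{admissible} if, for every $n$, it lies in a component of $\Ig_n^2$ containing a Hecke point;
\item \emph{$q$-good} if the $q_i/q_i'$ generate a module with $\rho=d$;
\item \emph{$z$-good} if the $z_i-z_i'$ are independent.
\end{itemize}

\subsection{A criterion}

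\begin{proposition}\label{crit}
If some admissible frame is both $q$-good and $z$-good, then Hecke points are dense in $Y$.
\end{proposition}
\begin{proof}
Choose $c$ with $\rho_c=d$ for the $q_i/q_i'$. Choose $n>c$ such that $\delta(z_1-z_1',\dots,z_d-z_d')$ has a positive lower bound on the frames congruent to ours modulo $p^n$. Let $Y_n\subset\Ig_n^2$ be the lift of $Y$ given by the frame. Suppose that Hecke points are not dense in $Y$. Then there is a connected affine open $U=\Spec R\subset\Ig_n^2$ such that $Y_n\cap U$ is non-empty, is closed in $U$, and has no Hecke point.

After shrinking $U$, there are \'etale coordinates $s_i$ from the first factor, and units $g_i$ representing $q_i/q_i'$ modulo $p^n$-th powers. The $s_i$ and $g_i$ together are \'etale coordinates on $U$. On $Y_n$, the $dg_i$ are independent in the differentials of the field $k(g,s^{p^c})$, because $\rho_c=d$. So each $s_i^{p^c}$ is separable over $k(g)$. Shrinking $U$ again, we find that $Y_n\cap U$ is the zero set of functions
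\[h_i=\Phi_i(s_i^{p^c},g),\qquad1\le i\le d,\]
where the $\Phi_i$ are polynomials and the $\partial_1\Phi_i(s_i^{p^c},g)$ are units.

\medskip\noindent\emph{Step 1: a local bound.}
We claim that there is an integer $C$ such that
\begin{equation}\label{hensel}
\max_i\deg h_i\ge-C\beta
\end{equation}
at every point $\gamma$, over a valued field, of every Hecke correspondence $T$ over $U$. If $\beta(\gamma)=0$, then $\gamma$ reduces to a Hecke point of $U$, so some $h_i$ is a unit. Otherwise write $\beta=\beta(\gamma)>0$. The implied constants below are independent of $T$ and $\gamma$.

By the implicit function theorem, $s$ identifies a neighbourhood $\mathbb D$ of the first projection of $\gamma$ with a polydisc of logarithmic radius $-O(\beta)$. Let $\tau$ be a local equation of a boundary component of a smooth toroidal compactification of $\Ag$. The Nullstellensatz gives $\log|\tau(\gamma)|\ge-O(\beta)$. After decreasing the logarithmic radius by $O(\beta)$, we may therefore assume that $\mathbb D$ lies in one residue class of the compactification, and that $|\tau/\tau(\gamma)-1|<1$ on $\mathbb D$.

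The prime-to-$p$ level covers are tame along the boundary. By Abhyankar's lemma they split over $\mathbb D$, so $\mathbb D$ lifts to $T$ through $\gamma$. Hecke correspondences extend to finite correspondences on $\Ag^*$. Since $\mathbb D$ is connected, its second projection lies in a single residue class of the normalization of $\Ag^*$ in $\Ig_n$. Decrease the logarithmic radius by $O(\beta)$ once more. By the Schwarz lemma, $\mathbb D$ then maps into $U$, with coordinates of degree $O(\beta)$.

On $T$ each $g_i$ is a $p^n$-th power. So on $\mathbb D$ the $h_i$ are analytic functions of the variables $s_i^{p^c}$, with Jacobian matrix $\operatorname{diag}(\partial_1\Phi_i)$. The inverse of this matrix has entries of degree $O(\beta)$. If \eqref{hensel} failed for large $C$, Hensel's lemma would give a common zero of the $h_i$ in $\mathbb D$. Then $T$ would meet $Y_n\cap U$. This proves the claim.

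\medskip\noindent\emph{Step 2: positivity.}
Choose a frame over $R^+$ that specializes to ours. Put $R_1=R[1/h_d]$, with function $\beta_1\ge\beta$, and put $t_j=h_j/h_d$ for $j<d$. Over $R_1$, let $\mu$ be the measure attached to the $2d-1$ elements $z_i-z_i'$ and $\br{t_j}$. Consider the divisorial function
\[\psi=\max\bigl(0,\ -\max_i\deg h_i-C\beta\bigr).\]
We claim that $\int\psi\,d\mu>0$.

The $h_i$ form a system of parameters at the generic point of $Y_n$. Blowing them up gives a divisorial valuation $\nu$ of $K=\operatorname{Frac}R$, centred at that point, with $\psi(\nu)\ge1$. Its residue field is finite over the rational function field $k(Y_n)(t_1,\dots,t_{d-1})$.

Take fine approximations $a_i\in R^+\cap K'$ of the $z_i-z'_i$. On each component above $Y_n$, they specialize to equally fine approximations for a frame congruent to ours modulo $p^n$. By the choice of $n$, there is therefore a constant $c_0>0$ such that
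\[[k(\nu'):k(a,t)]\ge c_0\,[k(\nu'):k(\nu)]\]
for every extension $\nu'$ of $\nu$ to $K'$, where $k(\nu')$ denotes the residue field. The left side is the intersection number of $\prod\deg^+a_i\prod\deg^+t_j$ with the divisor of $\nu'$. The effective divisor $\psi$ contains that divisor with multiplicity at least the ramification index. Summing over $\nu'$ and dividing by $[K':K]$ gives $\int\psi\,d\mu\ge c_0$.

\medskip\noindent\emph{Step 3: the contradiction.}
Lemma \ref{yuan}(b) now gives $0\ne f\in R_1^+$, $\eta>0$ and $M$ with
\[\deg f\le\psi-\eta\beta_1+M\Bigl(\sum\|z_i-z_i'\|+\sum\deg^+t_j\Bigr).\]
Let $n'$ be large. By admissibility and Lemma \ref{orbit}, the component of $\Ig_{n'}^2$ containing our frame contains a Hecke correspondence on which $h_d$ and the norm of $f$ do not vanish identically. In the part of this correspondence over $\Spec R_1$, choose a closed curve on which the $t_j$ are constant and this norm is not identically zero. Lift the curve to $\Spec R_1^+$, compatibly with the level $n'$ structure.

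Along the curve, the two bases correspond under the isogeny modulo $p^{n'}$. So $\|z_i-z_i'\|=O(p^{-n'})\beta_1$, by Proposition \ref{period}(a). Also $\psi=0$ there, by \eqref{hensel}. Hence $\deg f<0$ at every place at infinity of the curve. This is impossible for a non-zero regular function.
\end{proof}

It remains to find good frames. We may assume that $k$ is countable. A frame determines the subspace $L\subset E\oplus E'$ spanned by the $(\lambda_i,-\lambda_i')$. The dual bases likewise determine $L^*\subset E^\vee\oplus E'^\vee$. Call two subspaces \emph{transversal} if they meet in $0$ or span the whole space.

For $k'$ as in Proposition \ref{ax}, let $e(k')=\operatorname{trdeg}(Kk'/k')$, and let $N(k')\subset E^\vee\oplus E'^\vee$ be the space of linear relations among the coordinates of $q,q'$ in $\widehat{Kk'}\otimes\Q$. There are countably many $k'$. By Proposition \ref{ax}, $N(k')$ has codimension at least $e(k')$, and a frame fails to be $q$-good only if
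\begin{equation}\label{bad}
\dim L^*/(L^*\cap N(k'))<e(k')
\end{equation}
for some $k'$. In that case $L^*$ is not transversal to $N(k')$.

\subsection{Big monodromy}

\begin{proof}[Proof of Theorem \ref{big}]
Replacing $W$ by subvarieties of it, we may assume that $Y=V\times W$ has dimension $d$. By \cite{vH}, the component of $X\times X$ containing $Y$ has a Hecke point, so admissible frames exist. We show that every frame is $q$-good and $z$-good.

By independence of $\ell$ \cite{DA1}, the geometric monodromy group of the overconvergent isocrystal of $A$ on the smooth locus of $V$ has neutral component $G^{\rm der}$. By \cite[Theorem 1.1.1]{DA2}, the monodromy group of the underlying convergent isocrystal is the subgroup stabilizing the slope filtration; the same deduction is made in \cite{vH}. Pass to the graded pieces, whose monodromy group is the Zariski closure of the $p$-adic monodromy \cite{Cr}. We find that the Zariski closure of the monodromy of $H_0\oplus H_1$ on $V$ has Lie algebra containing $\g_0\cap\g^{\rm der}$.

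Over $\overline{\Q}_p$, each simple factor of $\g$ contributes to $E$ one non-trivial irreducible representation of its own Levi subalgebra. The Galois group of $\Q_p$ permutes these transitively. So the Lie algebra $\mathfrak h_V$ of the monodromy group of $V$ acts irreducibly and non-trivially on $E$.

The Lie algebra $\mathfrak h$ of the monodromy group of $Y$ contains $\mathfrak h_V\oplus0$. So an $\mathfrak h$-stable subspace of $E\oplus E'$ either contains $E$ or lies in $E'$. In both cases it is transversal to $L$. The same holds for the duals.

The compact monodromy group permutes the countably many spaces $N(k')$. By Baire's theorem its orbits are finite, so each $N(k')$ is $\mathfrak h$-stable. Hence the frame is $q$-good.

Next, every minimal dependent subspace $N\subset E\oplus E'$ satisfies $\mathfrak hN\subset\cl(N)$. For a line this follows from the Galois invariance of $r$. Otherwise $N$ injects into $\B$, and we apply Theorem \ref{pert} with $\phi\in\mathfrak h$ and $\phi_j=\exp(p^j\phi)$. Moreover $\cl(N)$ is spanned by minimal dependent subspaces. Indeed, if $N'\subset N$ is a hyperplane and $y\in\cl(N)\setminus N'$, then $N'+\Q_py$ contains one that does not lie in $N'$. So $\cl(N)$ is $\mathfrak h$-stable.

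If $L$ contained such an $N$, transversality would give $L+\cl(N)=E\oplus E'$. Then $r(L)=d$, contradicting the dependence of $N$. So the frame is $z$-good, and Proposition \ref{crit} applies.
\end{proof}

\subsection{Hilbert and orthogonal factors}

Without big monodromy we have to vary the frame. Choose a special point whose Hodge structure is defined by an imaginary quadratic field in which $p$ splits. In the orthogonal case, take the point given by a negative plane $\Pi\subset\mathsf L$ that is hyperbolic over $\Z_p$. Its reduction $x_0$ is ordinary, and hypersymmetric in the sense of \cite{CO}.

The centralizer of the Hodge structure is a $\Q$-subgroup of $G$ whose Lie algebra becomes $\g_0$ over $\Q_p$. Its $p$-integral rational points are Hecke self-isogenies of $x_0$, and they are dense in an open subgroup of its $\Q_p$-points. In the orthogonal case, a vector of unit norm in $\Pi^\perp$ gives a further self-isogeny, which acts on $E\cong\Pi^\perp\otimes\Q_p$ as a reflection. Let $\mathsf M\subset\mathrm{GL}(\Lambda)$ be the closed group generated by these self-isogenies, with Lie algebra $\mathfrak m$.

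Every component of $X$ contains a Hecke translate of $x_0$. Transport a basis of $\Lambda_{x_0}$ to such translates, and then to $Y$ within components of the tower $\Ig_n$. This gives a frame, and identifications $E=E'=E_{x_0}$, such that $(\lambda,u\lambda')$ is admissible for every $u\in\mathsf M$. The corresponding subspace is $L_u=\{(x,-ux)\}$. The set of $z$-good $u$ is open. By Lemma \ref{red} and Proposition \ref{crit}, Theorem \ref{diag} follows once we find $u\in\mathsf M$ that is both $q$-good and $z$-good.

\begin{proof}[Proof of Theorem \ref{diag} in the Hilbert case, and for $d=1$]
Here $E$ is a line over a field extension of $\Q_p$, and $\mathfrak m$ is that field. So $\mathfrak mx=E$ for all $x\ne0$, and likewise for $E^\vee$.

For a fixed subspace $N$, the $u$ with $L_u$ transversal to $N$ form a dense open set. Indeed, suppose that $\dim(L_u\cap N)$ is locally constant at $u$ and that $0\ne(x,-ux)\in N$. Differentiating in $u$ gives $0\oplus u\mathfrak mx\subset L_u+N$, so $L_u+N$ is the whole space. The same holds for $L_u^*$. By Baire's theorem the $q$-good $u$ are dense.

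Now choose $u$ such that $L_u$ injects into $\B$ and $r(L_u)$ is locally maximal. Suppose that $r(L_u)<d$. Take a subspace of $L_u$ of rank $r(L_u)$ and dimension $r(L_u)+1$. Let $(x,-ux)\ne0$ lie in its smallest dependent subspace. Theorem \ref{pert}, applied to the families $u\exp(p^j\phi)$ with $\phi\in\mathfrak m$, gives $0\oplus u\mathfrak mx\subset\cl(L_u)$. Then $\cl(L_u)$ is the whole space, a contradiction. So the open set of $z$-good $u$ is non-empty, and it contains a $q$-good element.
\end{proof}

In the orthogonal case with $d\ge2$, the group $\mathsf M$ is open in the similitude group $\mathrm{GO}(E)$ of a quadratic form $Q$. It contains the reflections $s_\alpha$ for a non-empty open set of vectors $\alpha$.

\begin{lemma}\label{refl}
\begin{enumerate}
\item[(a)] Some $u\in\mathsf M$ is $z$-good.
\item[(b)] Let $N\subset E\oplus E$ be transversal to no $L_u$ with $u$ in a given component of $\mathrm{GO}(E)$. Then $d$ is even and $N=N_1\oplus N_2$ with $N_1,N_2$ Lagrangian.
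\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that $r(L_u)<d$, and identify $L_u$ with $E$ by the first projection. Choose $\alpha$ with $s_\alpha\in\mathsf M$, such that $\alpha$ is not orthogonal to a given minimal dependent subspace of $L_u$, and $(0,u\alpha)\notin\cl(L_u)$. The last two conditions exclude only two proper subspaces. The hyperplane $L_u\cap L_{us_\alpha}$ then has the same closure as $L_u$, and $L_{us_\alpha}$ is not contained in this closure. So the rank increases, and we repeat.

(b) First let $\dim N=d$. The argument of (a), applied to the linear rank modulo $N$, gives $u$ with $L_u\oplus N=E\oplus E$. So $u$ lies outside the given component, and every $us_\alpha$ lies inside it.

The map $(x,y)\mapsto x+u^{-1}y$ is a bijection $N\to E$. It sends the non-zero space $N\cap L_{us_\alpha}$ to the line $\Q_p\alpha$. Hence $Q(ux)=Q(y)$ on a dense subset of $N$, and so on all of $N$. The same holds with $u$ replaced by $tu$, for scalars $t$ near $1$. Therefore $Q(x)=Q(y)=0$ on $N$, which gives the assertion.

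If $\dim N\ne d$, every $d$-dimensional subspace containing $N$, or contained in $N$, satisfies the hypothesis. These subspaces cannot all have isotropic projections.
\end{proof}

\begin{proof}[Proof of Theorem \ref{diag} in the orthogonal case]
By Lemma \ref{refl}(a), some component $\mathsf O$ of $\mathrm{GO}(E)$ contains a non-empty open set of $z$-good elements of $\mathsf M$. Suppose that none of them is $q$-good. Condition \eqref{bad} is Zariski closed in $u$. So by Baire's theorem it holds on all of $\mathsf O$ for a single $k'$.

By Lemma \ref{refl}(b) for $E^\vee$, the space $N(k')$ is a sum of two Lagrangians. Two Lagrangians in general position within their families meet in dimension $0$ or $1$. So \eqref{bad} forces $e(k')=d$, that is, $k'=k$. Thus the periods $q$ and $q'$ of $Y$ span Galois stable Lagrangians $S\subset E$ and $S'\subset E'$. For general $u$ in the other component $\mathsf O'$ we have $uS\cap S'=0$. Such a $u$ is $q$-good, because $L^*_u+N(k)$ is then the whole space.

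The arithmetic monodromy of $(H_0\oplus H_1)\otimes\Q$ on a smooth variety over a finite field is semisimple \cite[Theorem 1.1.2]{DA2}. Spreading out $Y$ and passing to a normal subgroup, we see that the monodromy of $Y$ over $k$ is semisimple too. So $S$ has a Galois stable complement $\bar S$, which we can adjust to be Lagrangian.

The projector onto $\bar S$ along $S$ is a Galois invariant element $\vartheta$ of $\mathfrak{go}(E)\cong\g_0\cap\g^{\rm der}$. It kills the extension class $q$. It therefore defines an endomorphism of $A[p^\infty]$, up to isogeny, over the smooth locus of $Y$. Proposition \ref{period}(c) gives $z(\bar S)=0$. In the same way $z'(\bar S')=0$ for a Lagrangian complement $\bar S'$ of $S'$.

Replacing both Lagrangians by complements preserves the parity of the dimension of their intersection. Hence $u\bar S\cap\bar S'=0$ for general $u\in\mathsf O'$. For such $u$, the space $L_u+(\bar S\oplus\bar S')$ is the whole of $E\oplus E'$, so $u$ is $z$-good. Since $\mathsf M$ meets $\mathsf O'$ in a non-empty open set, it contains an element that is both $q$-good and $z$-good.
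\end{proof}

\end{document}
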